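# The number of real zeros of almost all Hecke cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh and Sarnak predicted that a Hecke cusp form of weight $k$ has on the order of $\sqrt k\log k$ zeros on the boundary of the half fundamental domain. We prove that this is the true order of magnitude, on average and for almost all forms. The unit arc, and every other fixed boundary segment, typically carries on the order of $\sqrt k$ zeros. For almost all forms we also show that the zeros equidistribute in almost all balls down to the Planck scale, and that almost all zeros high in the cusp are real. All results are unconditional.

## 1. Introduction

Put
$$\delta_1=\{iy:y\ge1\},\qquad \delta_2=\{\tfrac12+iy:y\ge\tfrac{\sqrt3}2\},\qquad \delta_3=\{e^{i\alpha}:\tfrac\pi3\le\alpha\le\tfrac\pi2\}.$$
Zeros of a modular form for $SL_2(\mathbb Z)$ on $\delta^*=\delta_1\cup\delta_2\cup\delta_3$ are called *real*. All zeros of the Eisenstein series $E_k$ are real [RSD]. Reitzes, Vulakh and Young [RVY], motivated by the comparison with Hecke eigenforms, proved the same for the cusp forms $E_kE_\ell-E_{k+\ell}$ with $k,\ell$ large. They also counted the zeros on the arc and on the sides. We treat this counting problem for the Hecke eigenforms themselves.

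Let $\mathcal H_k$ be the set of normalized Hecke cusp forms
$$f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz)$$
of weight $k$. Write $Z_f(\gamma)$ for the number of zeros of $f$ on $\gamma$, with multiplicity. Ghosh and Sarnak [GS] predicted that $Z_f(\delta^*)$ has order $\sqrt k\log k$ and that $Z_f(\delta_3)$ has order $\sqrt k$. They also conjectured that almost all zeros above a height $Y\gg\sqrt{k\log k}$ are real.

### Previous results

For every form, Ghosh and Sarnak proved $Z_f(\delta^*)\gg k^{1/4-1/80-\varepsilon}$, and Matomäki [M] improved this to $k^{1/4-\varepsilon}$. Lester, Matomäki and Radziwiłł [LMR] obtained $k^{1/2-\varepsilon}$ under the Generalized Lindelöf Hypothesis. Unconditionally, they obtained $c(\varepsilon)\sqrt{k/\log k}$ for a proportion $1-\varepsilon$ of $\mathcal H_k$. Jääsaari [J] has analogous results in half-integral weight.

All these zeros lie in the region $y\gg\sqrt{k\log k}$, which contains only $O(\sqrt{k/\log k})$ zeros in total. To my knowledge, no growing lower bound was known on the arc or on any fixed compact segment.

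The known upper bounds come from equidistribution of zeros [R, HS], which gives $Z_f(\delta^*)=o(k)$. In [LMR], equidistribution is proved in balls of radius $k^{-1/168+\varepsilon}$ for almost all forms, and of radius $k^{-1/8+\varepsilon}$ under Lindelöf. Such results save only a small power of $k$.

### New results

Let $\mathbb P_k,\mathbb E_k$ denote uniform probability and expectation on $\mathcal H_k$. Let $\mathbb P,\mathbb E$ denote the same on $\bigcup_{K\le k\le 2K}\mathcal H_k$, where $K\to\infty$.

**Theorem 1.** *Let $j\in\{1,2\}$.*

*(a) There is an absolute constant $c>0$ such that $\mathbb P\big(Z_f(\delta_j)\ge c\sqrt k\log k\big)\to1$.*

*(b) $\mathbb E\,Z_f(\delta^*)\ll\sqrt K\log K$.*

*(c) For each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that $\mathbb P_k\big(Z_f(\delta_j)\ge c(\varepsilon)\sqrt k\log k\big)\ge1-\varepsilon$ for every large even $k$.*

Thus $\mathbb E\,Z_f(\delta^*)\asymp\sqrt K\log K$. Moreover, if $\psi(k)\to\infty$ arbitrarily slowly, then a density one set of Hecke cusp forms satisfies
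$$c\sqrt k\log k\le Z_f(\delta^*)\le\psi(k)\sqrt k\log k .$$

**Theorem 2.** *Let $\gamma$ be a fixed compact segment of positive length in $\delta_1$, $\delta_2$ or $\delta_3$. Then $\mathbb E\,Z_f(\gamma)\asymp_\gamma\sqrt K$. For each $\varepsilon>0$ there is $c=c(\varepsilon,\gamma)>0$ such that, for large $K$,*
$$\mathbb P\big(c\sqrt k\le Z_f(\gamma)\le c^{-1}\sqrt k\big)\ge1-\varepsilon .$$

**Theorem 3.** *Suppose that $r\to0$ and $r\sqrt K\to\infty$. Choose $f$ according to $\mathbb P$, and independently choose $z$ in the fundamental domain according to normalized hyperbolic area. Let $B(z,r)$ be the hyperbolic ball. Then $Z_f(B(z,r))/(kr^2/4)\to1$ in probability.*

The scale is optimal, since the conclusion is impossible when $r\sqrt K$ is a small constant.

**Theorem 4.** *There are sets $\mathcal S_k\subset\mathcal H_k$ with $\mathbb P_k(\mathcal S_k)\to1$ and the following property. Uniformly for $f\in\mathcal S_k$ and $Y\ge\sqrt{k\log k}$ with $k/Y\to\infty$, the form $f$ has $(1+o(1))k/(4\pi Y)$ inequivalent zeros with $y\ge Y$, and all but $o(k/Y)$ of them are real.*

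These theorems concern almost all forms, not every form, and the upper bounds use the average over $k$. We do not obtain the asymptotic constants suggested by the random model of [GS], nor the conjectured equal split between $\delta_1$ and $\delta_2$.

### Method

At height $y\asymp K/N$, the form is a sum of about $N/\sqrt K$ consecutive Fourier terms with $n\approx N$. If $N\le K$, products of two integers this close together are almost distinct. A large sieve inequality without $\varepsilon$-loss then bounds the variance of the mass of $f$ in a ball of radius $R/\sqrt K$, even for bounded $R$.

By Jensen's formula, zeros can cluster only where this mass is abnormal. A stopping time argument in $R$ then gives the upper bound. The lower bounds come from second and fourth moments along the geodesic. For variances of mass at fixed scale, see [LS, Z].

## 2. A large sieve inequality

Write $\lambda=\lambda_f$. We use Deligne's bound $|\lambda(n)|\le\tau(n)$ and the Hecke relation
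$$\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2).\tag{2.1}$$
Put $L_f=L(1,\mathrm{sym}^2f)/\zeta(2)$. By Lau and Wu [LW, §6],
$$\mathbb E_k L_f^A\ll_A1\quad\text{for every real }A.\tag{2.2}$$
In particular $L_f\gg k^{-\varepsilon}$ and $\mathbb P(L_f\le t)\ll t$.

For a $C^1$ function $a$ of the real variable $k\in[K,2K]$, put $|a|_*=\max_k(|a|+K|\partial_ka|)$. A *linear form* is an expression $X=\sum_na_n(k)\lambda(n)$. Define the norms
$$[X]^2=\sum_n|a_n|_*^2\,(1+n/K^2)^4,\qquad \|X\|^2=\mathbb E\big(|X|^2/L_f\big).$$
Polynomials in the $\lambda(n)$ are regarded as linear forms through (2.1). By (2.2) and Cauchy–Schwarz, $\mathbb E|X|\ll\|X\|$.

The following is a version of the Deshouillers–Iwaniec large sieve [DI]. We need it without the usual factor $K^\varepsilon$.

**Lemma 1.** $\|X\|\ll[X]$.

*Proof.* First let the $a_n$ be constant in $k$ and supported on $n\le Q$, with $\sum|a_n|^2=1$. We claim that
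$$\|X\|^2\ll1+(Q/K^2)^3.\tag{2.3}$$
Fix $h\in C_c^\infty(0,\infty)$ with $h\ge1_{[1/2,2]}$. Petersson's formula reads
$$\frac{12}{k-1}\sum_{f\in\mathcal H_k}\frac{\lambda(m)\lambda(n)}{L_f}=1_{m=n}+2\pi i^{k}\sum_{c\ge1}\frac{S(m,n;c)}cJ_{k-1}(t),\qquad t=\frac{4\pi\sqrt{mn}}c.\tag{2.4}$$
By [ILS, Corollary 8.2] there are Schwartz functions $g_\pm$, depending only on $h$, such that
$$\frac1K\sum_{2\mid k}i^kh\Big(\frac{k-1}K\Big)J_{k-1}(t)=t^{-1/2}\sum_\pm e^{\pm it}g_\pm(K^2/t)+O(t/K^5).$$
Insert $h$ by positivity and apply these formulas. The term $1_{m=n}$ contributes $O(1)$. Weil's bound gives $\sum_c|S(m,n;c)|c^{-2}\ll Q^{1/2}$, so the error term contributes $O(Q^{5/2}/K^5)$.

For the remaining terms we use the double large sieve [IK, Theorem 7.2]. For real numbers $|x_m|\le A$ and $|y_n|\le B$, it states that
$$\Big|\sum_{m,n}\alpha_m\beta_ne(x_my_n)\Big|^2\ll(1+AB)\sum_{|x_m-x_{m'}|\le1/B}|\alpha_m\alpha_{m'}|\sum_{|y_n-y_{n'}|\le1/A}|\beta_n\beta_{n'}|.$$
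Take $x_m=\sqrt m$, $y_n=\pm2\sqrt n/c$, $A=\sqrt Q$ and $B=2\sqrt Q/c$. The summation conditions force $|m-m'|\le c$ and $|n-n'|\le c$. Hence
$$\sum_{m,n\le Q}\alpha_m\beta_ne(\pm2\sqrt{mn}/c)\ll c\sqrt Q\,\|\alpha\|_2\|\beta\|_2 .$$
Now open $S(m,n;c)$ into at most $c$ terms and apply Mellin inversion to $g_\pm$ on $\operatorname{Re}s=3$. This separates $m$ from $n$ everywhere except in $e^{\pm it}$. The total contribution is
$$\ll K^{-6}\sum_c(Q/c)^{5/2}\,c\sqrt Q\ll(Q/K^2)^3 .$$
This proves (2.3).

Splitting $n>K^2$ into dyadic ranges and applying Cauchy–Schwarz gives the lemma for all constant coefficients. In general, write $a_n(k)=a_n(K)+\int_K^ka_n'(t)\,dt$ and apply Minkowski's inequality. ∎

## 3. Quadratic sums near the diagonal

In Sections 3–7 we assume
$$\sqrt K\le N\le K,\qquad H=N/\sqrt K,$$
so that $H\ge1$ and $H^2\le N$. Weight functions may depend on $k$.

**Lemma 2.** *Let $0<D\le U\le N$ and $UD\le N$. Suppose that*
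$$|W(m,n)|_*\ll\frac1U\Big(1+\frac{|m-N|+|n-N|}U+\frac{|m-n|}D\Big)^{-10}.$$
*Then $\big[\sum_{m\ne n}\lambda(m)\lambda(n)W(m,n)\big]^2\ll D/U$.*

*Proof.* By (2.1) the sum equals $\sum_d\sum_{a\ne b}W(da,db)\lambda(ab)$. For $j\ge0$ put $U'=2^jU$ and $D'=2^jD$. Let $\mathcal T_j$ be the set of triples $(d,a,b)$ with
$$|da-N|\le U',\qquad|db-N|\le U',\qquad0<d|a-b|\le D'.$$
Then $|\mathcal T_j|\le\sum_{d\le D'}(3U'/d)(2D'/d)\ll4^jUD$.

We claim that a given integer $\nu$ equals $ab$ for only $O((1+U'D'/N)^2)=O(16^j)$ triples in $\mathcal T_j$.

Suppose first that $U'>N/2$. A triple is determined by $\nu$, $d$ and $a-b$, so there are at most $2D'^2\ll(U'D'/N)^2$ triples.

Suppose next that $U'\le N/2$. Then $|d\sqrt\nu-N|\le U'$ and $\sqrt\nu\ge N/(2D')$, which leaves at most $1+4U'D'/N$ values of $d$. Also
$$0\le a+b-2\sqrt\nu=\frac{(a-b)^2}{(\sqrt a+\sqrt b)^2}\le\frac{D'^2}{2N},$$
which leaves $O(1+U'D'/N)$ values of $a+b$. Each determines $\{a,b\}$. This proves the claim.

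Put $\mathcal T_{-1}=\emptyset$. On $\mathcal T_j\setminus\mathcal T_{j-1}$ we have $|W|_*\ll2^{-10j}/U$ and $ab\ll4^jK^2$. This part of the sum therefore has
$$[\,\cdot\,]^2\ll4^{4j}\cdot16^j\cdot4^jUD\cdot2^{-20j}U^{-2}=2^{-6j}D/U.$$
The triangle inequality completes the proof. ∎

For $1\le U\le N$ define
$$\Lambda_U=\sum_{a\le U}\frac{\lambda(a^2)}a,\qquad\bar\tau(N,U)=\frac1U\sum_{n\ge1}\tau(n)e^{-|n-N|/U}.$$
Note that $1\ll\bar\tau\ll K^\varepsilon$.

**Lemma 3.** *Let $1\le U\le N$. Suppose that $|W(t)|_*\ll U^{-1}e^{-|t-N|/U}$, and that $W$ and $K\partial_kW$ have total variation $O(1/U)$ on $t>0$. Put $c_W=\int_0^\infty W(t)\,dt$. Then*
$$\Big[\sum_n\lambda(n)^2W(n)-c_W\Lambda_U\Big]^2\ll\frac{\bar\tau(N,U)}U.$$

*Proof.* We have $\sum_n\lambda(n)^2W(n)=\sum_a\lambda(a^2)\sum_dW(da)$. For $a\le U$, the variation bound gives $|\sum_dW(da)-c_W/a|_*\ll1/U$. These $a$ contribute $O(1/U)$.

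For $a>U$ we have $\sum_de^{-|da-N|/(2U)}\ll1$, so Cauchy–Schwarz gives
$$\Big|\sum_dW(da)\Big|_*^2\ll U^{-2}\sum_de^{-3|da-N|/(2U)}.$$
Since $a/K\le1+|da-N|/U$, we also have $(1+a^2/K^2)^4\ll e^{|da-N|/(2U)}$. Summing over $a$ gives $O(\bar\tau/U)$. ∎

**Lemma 4.** *There is a linear form $\tilde L$ such that $\tilde L=L_f+O(K^{-1/500})$ for every $f$, and $[\tilde L-\Lambda_U]^2\ll U^{-1}+K^{-9/10}$ for $1\le U\le K$.*

*Proof.* Put $Q=K^{1.01}$ and $\tilde L=\sum_a\lambda(a^2)a^{-1}h_0(a/Q)$. Here $h_0$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. We have $\sum\lambda(a^2)a^{-s}=L(s,\mathrm{sym}^2f)/\zeta(2s)$. Apply Mellin inversion and move the argument of this series to $\operatorname{Re}s=3/4$. The convexity bound gives $\tilde L-L_f\ll K^{1/4+\varepsilon}Q^{-1/4}$. Finally,
$$[\tilde L-\Lambda_U]^2\ll\sum_{U<a\le2Q}a^{-2}(1+a/K)^8\ll U^{-1}+Q^7/K^8.\qquad∎$$

## 4. The form is rarely small on a ball

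Put $\kappa=(k-1)/2$, $\varphi(t)=t-1-\log t$ and $w(t)=e^{-\kappa\varphi(t)}$. Then
$$F(x+iy):=\Big(\frac{2\pi ey}\kappa\Big)^\kappa f(x+iy)=\sum_n\lambda(n)\,w\Big(\frac{2\pi ny}\kappa\Big)e(nx).$$
Since $\varphi(t)\ge\frac14\min(|t-1|^2,|t-1|)$, for large $K$ we have
$$|w(t)|_*\ll e^{-K\varphi(t)/4}\ll e^{-4\sqrt K|t-1|}.\tag{4.1}$$

Put $y_N=\kappa/(2\pi N)$. A *centre* is a pair $(x,N)$, independent of $f$, and it represents the point $x+iy_N$. For $\zeta=\xi+i\eta$ with $|\eta|\le\sqrt K/2$, set
$$s=\frac\eta{\sqrt K},\qquad N_s=\frac N{1+s},\qquad z(\zeta)=x+iy_N+\frac{y_N\zeta}{\sqrt K},$$
and
$$\Phi(\zeta)=H^{-1/2}F(z(\zeta))=H^{-1/2}\sum_n\lambda(n)w(n/N_s)e(nx)\exp\Big(\frac{i\kappa n\xi}{KH}\Big).$$
The holomorphic function $G(\zeta)=H^{-1/2}(e/N)^\kappa e^{-i\kappa\zeta/\sqrt K}f(z(\zeta))$ satisfies
$$|G(\zeta)|=e^{\kappa\varphi(1+s)}|\Phi(\zeta)|,\qquad0\le\kappa\varphi(1+s)\le\eta^2.\tag{4.2}$$
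By (4.1),
$$|w(n/N_s)|_*\ll e^{-2|n-N_s|/H}.\tag{4.3}$$
After multiplication by $\exp(-i\kappa N_s\xi/(KH))$, the value $\Phi(\zeta)$ is thus a linear form with $|a_n|_*\ll(1+|\xi|)H^{-1/2}e^{-|n-N_s|/H}$. Lemma 1 gives
$$\mathbb E|\Phi(\zeta)|\ll1+|\zeta|.\tag{4.4}$$

**Proposition 5.** *Uniformly in the centre and in $1\le R\le\sqrt K/8$,*
$$\mathbb P\Big(\max_{|\zeta|\le R}|\Phi(\zeta)|<\frac1R\Big)\ll\beta(N,R):=R^{-3/2}+\Big(\frac{\bar\tau(N,RH)}{RH}\Big)^{5/6}.$$

*Proof.* Fix a smooth $\chi\ge0$, supported in $[-\frac12,\frac12]$, with integral $1$. Put $\hat\chi(v)=\int\chi(t)e^{itv}dt$, $U=RH$ and $D=H/R$. Consider the local mass
$$M=\frac1{R^2}\iint\chi(\xi/R)\chi(\eta/R)|\Phi(\zeta)|^2\,d\xi\,d\eta.$$
Expanding the square gives
$$M=\sum_{m,n}\lambda(m)\lambda(n)\,e((m-n)x)\,\hat\chi\Big(\frac{\kappa(m-n)}{KD}\Big)W(m,n),$$
where
$$W(m,n)=\frac1U\int\chi(\eta/R)\,w(m/N_s)\,w(n/N_s)\,d\eta .$$
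In this integral $|N_s-N|\le U$ and $|dN_s/d\eta|\asymp H$. Use half of the decay in (4.3) to integrate over $\eta$, and keep the other half. This gives
$$|W(m,n)|_*\ll U^{-1}e^{-(|m-N|+|n-N|)/U}.$$
Since $\hat\chi$ is a Schwartz function and $UD=H^2\le N$, Lemma 2 applies. The terms $m\ne n$ have $[\,\cdot\,]^2\ll R^{-2}$.

On the diagonal, the substitution $v=t/N_s$ gives
$$W(t,t)=\frac{\sqrt K}U\int_0^\infty\Psi(vN/t)\,w(v)^2\,\frac{dv}v,\qquad\Psi(\rho)=\rho\,\chi\big(\sqrt K(\rho-1)/R\big).$$
The function $\Psi$ has total variation $O(1)$, and $\int|w(v)^2|_*\,dv/v\ll K^{-1/2}$. So Lemma 3 applies, with $c_W\asymp1$ and $|c_W|_*\ll1$. Together with Lemmas 1 and 4, and since $R\le\sqrt K$, this yields
$$\|M-c_W\tilde L\|^2\ll R^{-9/5}+\bar\tau(N,U)/U .$$

Let $\mathcal E$ be the event $M\le c_WL_f/4$. For large $K$ we have $\tilde L\ge L_f/2$, so $|M-c_W\tilde L|\gg L_f$ on $\mathcal E$. Hence $\mathbb E(L_f1_{\mathcal E})\ll R^{-9/5}+\bar\tau/U$. By Hölder's inequality and (2.2),
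$$\mathbb P(\mathcal E)\le\big(\mathbb E(L_f1_{\mathcal E})\big)^{5/6}\big(\mathbb EL_f^{-5}\big)^{1/6}\ll\beta(N,R).$$
If $\max_{|\zeta|\le R}|\Phi|<1/R$, then $M<R^{-2}$. So either $\mathcal E$ occurs or $L_f\ll R^{-2}$. The latter has probability $O(R^{-2})$. ∎

## 5. Upper bounds

The modular transformation $z\mapsto1/(1-z)$ sends $e^{i\alpha}$ to $\frac12+\frac i2\cot\frac\alpha2$. It therefore identifies $\delta_3$ with $\{\frac12+iy:\frac12\le y\le\frac{\sqrt3}2\}$. So we need only consider the lines $x\in\{0,\frac12\}$ with $y\ge\frac12$.

Parametrize such a line by $y=y_N$ and $u=\log N$. Then $du$ is hyperbolic length, and $y\ge\frac12$ implies $u\le\log K-1$. For an interval $J$, let $Z(J)$ be the number of zeros of $f$ on the line with $u\in J$.

We start with a crude bound valid for every form. Put $q=e(z)$. The function $f/q$ equals $1$ at $q=0$, and is at most $e^{O(K\log K)}$ on the circle $|q|=e^{-\kappa/(2N)}$. In Jensen's formula for this circle, each zero with $y\ge y_N$ contributes at least $\kappa/(2N)$. Hence
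$$Z((-\infty,\log N])\ll N\log K.\tag{5.1}$$

For $1\le R\le\sqrt K/8$, call $(N,R)$ *good* for $f$ if
$$\max_{|\zeta|\le R}|\Phi(\zeta)|\ge\frac1R\qquad\text{and}\qquad\frac1{2\pi}\int_0^{2\pi}|\Phi(4Re^{i\alpha})|\,d\alpha\le R^3 .$$
Otherwise call it *bad*. By Proposition 5 and (4.4), it is bad with probability $O(\beta(N,R))$.

**Lemma 6.** *If $(N,R)$ is good, then $G$ has $O(R\min(R,H))$ zeros on the segment $[-iR,iR]$.*

*Proof.* Choose $|\zeta_0|\le R$ with $|G(\zeta_0)|\ge1/R$. Apply the Poisson–Jensen formula at $\zeta_0$ in the disc of radius $4R$. The Poisson kernel is at most $5/3$. By (4.2) and concavity of the logarithm, the boundary term is at most $\log(\frac53R^3)+16R^2$. Each zero $\rho$ with $|\rho|\le2R$ contributes
$$\log\Big|\frac{16R^2-\bar\rho\zeta_0}{4R(\zeta_0-\rho)}\Big|\ge\log\frac76 .$$
So there are $O(R^2)$ zeros in $|\zeta|\le2R$.

Since $f(z+1)=f(z)$, the zeros of $G$ have real period $\sqrt K/y_N\asymp H$. Each zero on $[-iR,iR]$ thus has $\gg\max(1,R/H)$ translates in $|\zeta|\le2R$. The lemma follows. ∎

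**Proposition 7.** *Let $J\subset[\frac12\log K,\log K]$ have length $1/8$ and midpoint $\log N$. Then*
$$\mathbb E\,Z(J)\ll\sqrt K\,\big(1+H^{-2/3}\log K\big).$$

*Proof.* To a subinterval $I$ with midpoint $\log N_I$, attach $R_I=\sqrt K|I|$ and $H_I=N_I/\sqrt K\asymp H$. Call $I$ good if $(N_I,R_I)$ is good. The segment in Lemma 6 covers $I$, so a good $I$ satisfies
$$Z(I)\ll R_I\min(R_I,H).$$

Bisect $J$ repeatedly until $1\le R_I<2$, and call the final intervals leaves. Suppose that $J$ is good. Then each leaf lies in a smallest good dyadic interval, which either is the leaf itself or has a bad half. If $J$ is bad, we use (5.1). In all cases,
$$Z(J)\ll\sqrt K+\sum_{I\text{ bad}}R_I\min(R_I,H)+1_{J\text{ bad}}\,N\log K.\tag{5.2}$$

There are $\sqrt K/(8R)$ intervals with $R_I=R$. Their centres $N_I\asymp N$ are $\gg RH$ apart. Hence $\sum_Ie^{-|n-N_I|/(RH_I)}\ll e^{-n/N}$, and
$$\sum_{R_I=R}\bar\tau(N_I,RH_I)\ll\frac1{RH}\sum_n\tau(n)e^{-n/N}\ll\frac{\sqrt K}R\log K .$$
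By concavity, the expected number of bad intervals with $R_I=R$ is
$$\ll\frac{\sqrt K}R\Big(R^{-3/2}+\Big(\frac{\log K}{RH}\Big)^{5/6}\Big).$$
Summing over the dyadic values of $R$, the middle term of (5.2) has mean
$$\ll\sqrt K\sum_R\Big(R^{-1/2}+\frac{\min(R,H)\log K}{(RH)^{5/6}}\Big)\ll\sqrt K\big(1+H^{-2/3}\log K\big).$$
The last term has mean $\ll(K^{-3/4}+N^{-5/6}\log K)\,N\log K\ll\sqrt K$. ∎

Cover $[\frac12\log K,\log K]$ by $O(\log K)$ such intervals with bounded overlap. The values $H^{-2/3}$ decrease geometrically, so the total mean is $O(\sqrt K\log K)$. By (5.1), the range $u\le\frac12\log K$ also contributes $O(\sqrt K\log K)$. This proves **Theorem 1(b)**.

A fixed compact segment $\gamma$ is covered, for all $k\in[K,2K]$ at once, by $O_\gamma(1)$ intervals with $H\asymp_\gamma\sqrt K$. With Markov's inequality, this proves the **upper bounds in Theorem 2**.

## 6. Lower bounds

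Put $\theta=1/1000$ and $\Lambda=\Lambda_{K^\theta}$. In this section $x\in\{0,\frac12\}$ and $H\ge K^\theta$. With $N=e^u$, define
$$v_n(u)=H^{-1/2}w(n/N),\qquad S(u)=\sum_n\lambda(n)e(nx)v_n(u),\qquad V(u)=\sum_n\lambda(n)^2v_n(u)^2.$$
The function $S$ is real, and its zeros are those of $f$ on the line.

We write $\langle\cdot\rangle_J$ for the average over $J$, and $aJ$ for the concentric dilate of $J$. For a function $g$ put
$$g_T(u)=\frac1T\int_0^Tg(u+t/\sqrt K)\,dt.$$

We detect sign changes by the classical comparison of $|\int S|$ with $\int|S|$. For related arguments with Maass forms, see [GRS, Ki].

**Lemma 8.** *Let $B\ge1$, $T=64B^2\le|J|\sqrt K/4$ and $\sigma>0$. Suppose that*
$$\langle S^2\rangle_{J/2}\ge\sigma^2,\qquad\langle S^4\rangle_{2J}\le B\sigma^4,\qquad\langle (S_T)^2\rangle_J\le B\sigma^2/T.$$
*Then $Z(2J)\gg B^{-3}|J|\sqrt K$.*

*Proof.* Hölder's inequality gives $\langle|S|\rangle_{J/2}\ge\sigma/(2\sqrt B)$. Hence $\langle|S|_T\rangle_J\ge\sigma/(4\sqrt B)$, whereas $\langle|S_T|\rangle_J\le\sigma/(8\sqrt B)$.

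Let $E$ be the set of $u\in J$ such that $S$ changes sign in $(u,u+T/\sqrt K)$. Outside $E$ we have $|S|_T=|S_T|$. Therefore
$$\frac\sigma{8\sqrt B}\le\langle1_E|S|_T\rangle_J\le\Big(\frac{|E|}{|J|}\Big)^{3/4}(2B)^{1/4}\sigma .$$
So $|E|\gg|J|/B$. On the other hand, $|E|\le Z(2J)T/\sqrt K$. ∎

**Proposition 9.** *Fix $\ell\in(0,1]$. Let $|J|=\ell$ and $3J\subset[(\frac12+\theta)\log K,\log K]$. The following hold uniformly in $J$ for large $K$.*

*(i) For each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that $\mathbb P\big(Z(2J)<c(\varepsilon)\ell\sqrt K\big)\le\varepsilon$.*

*Suppose in addition that $\ell=1$ and $H\le K^{2\theta}$ on $3J$. Then:*

*(ii) $\mathbb P(Z(2J)<c\sqrt K)=o(1)$ for an absolute $c>0$.*

*(iii) Statement (i) holds for $\mathbb P_k$, with $K=k$.*

*Proof of (i).* We write $o_P(1)$ for a quantity tending to $0$ in probability, uniformly in $J$. Put $c_k=\sqrt K\int_0^\infty w^2\asymp1$. Lemmas 2 and 3 with $U=D=H$, together with $[\Lambda_H-\Lambda]^2\ll K^{-\theta}$ and $[\Lambda]\ll1$, give
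$$[V(u)-c_k\Lambda]=o(1),\qquad[S(u)^2]\ll1\qquad(u\in3J).\tag{6.1}$$

Fix $T\ge1$, and let $N,H$ now refer to the midpoint of $J$. Expand $\langle S^2\rangle_{J/2}$ and $\langle(S_T)^2\rangle_J$ as sums of $\lambda(m)\lambda(n)$. The weights have $|\cdot|_*\ll_\ell1/N$. By (4.1), they are negligible unless $m,n\asymp N$ and $|m-n|\le HK^{\theta}$.

Apply (2.1) to the terms $m\ne n$, writing $m=da$ and $n=db$. For each $d$ there are $O(NHK^\theta/d^2)$ pairs $(a,b)$. Each product $ab\ll K^2$ arises at most $\tau(ab)\ll K^\theta$ times. So both off-diagonal parts satisfy
$$[\,\cdot\,]\ll\sum_{d\le K}\frac{(NH)^{1/2}K^\theta}{Nd}\ll K^{-1/4+2\theta}.\tag{6.2}$$

For the diagonal part of $\langle(S_T)^2\rangle_J$, note that $\int_{2J}v_n\ll(HK)^{-1/2}$. This gives $(v_n)_T\ll H^{-1/2}/T$ on $J$, and so $\int_J(v_n)_T^2\ll1/(TN)$. If $\log n\in2J$, then $\int_{3J}v_n^2\gg1/N$. All other $n$ are negligible. Hence this diagonal part is at most $CT^{-1}\langle V\rangle_{3J}+o(1)$, with $C$ absolute.

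By Lemma 1, we conclude that
$$\langle S^2\rangle_{J/2}=c_k\Lambda+o_P(1),\qquad\langle(S_T)^2\rangle_J\le\frac{Cc_k\Lambda}T+o_P(1),\qquad\mathbb E\frac{\langle S^4\rangle_{2J}}{L_f}\ll1.\tag{6.3}$$
Lemmas 1 and 4 give $\Lambda=L_f+o_P(1)$, so
$$\lim_{t\to0^+}\limsup_{K\to\infty}\mathbb P(\Lambda\le t)=0.\tag{6.4}$$

By (2.2), (6.3) and (6.4), outside an event of probability $\varepsilon/2$ we have $\Lambda\gg_\varepsilon1$ and $\langle S^4\rangle_{2J}\ll_\varepsilon1$. Take $\sigma^2=c_k\Lambda/2$, choose $B$ large in terms of $\varepsilon$, and put $T=64B^2$. By (6.3), Lemma 8 applies outside a further event of probability $o(1)$.

*Proof of (ii).* We show that $B$ can now be taken absolute. Let $e_4(u)$ be the fourth elementary symmetric function of the numbers $\lambda(n)e(nx)v_n(u)$, and let $p_j$ be their power sums. Newton's identity states that
$$24e_4=S^4-6S^2V+3V^2+8Sp_3-6p_4.$$
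Since $|p_3|\le V^{3/2}$ and $p_4\le V^2$, it gives
$$S^4\le48e_4+O(V^2).\tag{6.5}$$

The average $\langle e_4\rangle_{2J}$ is a sum of $\lambda(n_1)\cdots\lambda(n_4)$ over $n_1<\dots<n_4$, with weights $|\cdot|_*\ll1/N$. These weights are negligible unless $n_1\asymp N$ and $n_4-n_1\le h:=K^{3\theta}$. By (2.1),
$$\lambda(n_1)\cdots\lambda(n_4)=\sum_{d_1,d_2,d_3}\lambda\Big(\frac{n_1n_2n_3n_4}{(d_1d_2d_3)^2}\Big),$$
where $d_1\mid(n_1,n_2)$, $d_2\mid(n_3,n_4)$ and $d_3\mid(n_1n_2/d_1^2,\,n_3n_4/d_2^2)$. The $n_i$ are distinct, so their pairwise greatest common divisors are at most $h$. Thus $d_1,d_2\le h$ and $d_3\le h^4$.

Fix the three differences $n_i-n_1$ and the three $d_i$, in at most $h^9$ ways. What remains is a sum of $O(N)$ eigenvalues at distinct integers of size $O(N^4)=O(K^2H^4)$. Therefore
$$[\langle e_4\rangle_{2J}]\ll h^9H^8N^{-1/2}\ll K^{43\theta-1/4}=o(1).$$
Now (6.1), (6.5), Lemma 1 and (2.2) give $\langle S^4\rangle_{2J}\le C'\Lambda^2+o_P(1)$, with $C'$ absolute. By (6.4), the $o_P(1)$ terms here and in (6.3) can be absorbed with probability $1-o(1)$. So Lemma 8 applies with an absolute $B$.

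*Proof of (iii).* By [ILS, Corollary 2.2], the left side of (2.4) equals $1_{m=n}+O(k^{-5/6}(mn)^{1/3})$. Thus every linear form satisfies
$$\mathbb E_k\big(|X|^2/L_f\big)\ll[X]^2+k^{-5/6}\Big(\sum_n|a_n(k)|\,n^{1/3}\Big)^2.\tag{6.6}$$
For the linear forms in (6.1) and (6.2), trivial estimation gives
$$\sum_n|a_n|n^{1/3}\ll N^{2/3+o(1)}H\ll k^{1/3+4\theta}.$$
The last term of (6.6) is then $o(1)$. So (6.3) holds for $\mathbb P_k$, and it remains to prove (6.4) for $\mathbb P_k$.

Fix $A\ge1$. By Lemma 1 and (6.6), $|\Lambda-\Lambda_A|$ has mean $O(A^{-1/2})+o(1)$ under both $\mathbb P$ and $\mathbb P_k$. For each fixed $n$, the mean $\mathbb E_k\lambda(n)$ converges as $k\to\infty$ [S]. By (2.1), all moments of the bounded variable $\Lambda_A$ converge. It therefore has the same limit law under $\mathbb P_k$ and under $\mathbb P$. Letting $A\to\infty$ gives
$$\limsup_k\mathbb P_k(\Lambda\le t)\le\limsup_K\mathbb P(\Lambda\le2t).$$
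So (6.4) holds for $\mathbb P_k$, and the proof of (i) goes through. ∎

**Proof of Theorem 1(a) and (c).** Choose $\gg\log K$ intervals $J$ as in (ii), with the $2J$ disjoint. They lie on $\delta_1$ when $x=0$, and on $\delta_2$ when $x=\frac12$. By Markov's inequality, the probability that more than half of them fail is at most twice the largest individual failure probability. Part (ii) gives (a), and part (iii) gives (c). ∎

**Proof of the lower bounds in Theorem 2.** The segment $\gamma$ corresponds to a $u$-interval $J_k$ of fixed length. This interval moves by less than $1$ as $k$ runs over $[K,2K]$. Cover $\bigcup_kJ_k$ by $O_\gamma(1)$ consecutive intervals $2J$, so short that every $J_k$ contains one of them. Apply (i) to each and take a union bound. The lower bound for the mean follows. ∎

## 7. Proof of Theorem 3

We use the subharmonic compactness argument of [SZ, R], with Proposition 5 in place of quantum unique ergodicity.

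The region $y>Y$ has measure $O(1/Y)$, so we may restrict to $y\le Y$ with $Y$ fixed. For every $f$, the pair $(x,u)$ then has bounded density, supported in one fixed rectangle of area $O_Y(1)$. It therefore suffices to prove the theorem at $z=x+iy_N$, for an arbitrary sequence of centres with $K\ll N\le K/e$.

Put $R=r\sqrt K$, so that $R\to\infty$ and $R=o(\sqrt K)$. On $|\zeta|<2$ define
$$g(\zeta)=\frac K{\kappa R^2}\log|G(R\zeta)|,\qquad g_0(\zeta)=\tfrac12(\operatorname{Im}\zeta)^2.$$
Then $g$ is subharmonic. By (4.2),
$$g-g_0=\frac K{\kappa R^2}\log|\Phi(R\zeta)|+o(1).$$

*Upper bound.* By (4.4), with probability $1-o(1)$ we have $\iint_{|\zeta|\le3R}|\Phi|\le R^4$. Apply the sub-mean value inequality to $|G|$ on unit discs. On these discs $\kappa\varphi(1+s)$ varies by $O(R)$. We get $|\Phi|\le e^{O(R)}$ on $|\zeta|\le2R$, and so $g\le g_0+o(1)$.

*Lower bound.* Fix a closed disc $\mathcal D\subset\{|\zeta|<2\}$. For a small fixed $\varepsilon$, put $\rho=\varepsilon R$. Consider the finitely many centres
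$$(x+a\rho/H,\ N+b\rho H),\qquad a,b\in\mathbb Z,\quad|a|,|b|\le3/\varepsilon.$$
For every $k$, the corresponding points are $O(\rho)$-dense in $|\zeta|<2R$. So if $\varepsilon$ is small enough, the disc of radius $\rho$ attached to one of them lies in $R\mathcal D$. Apply Proposition 5 at all these centres. With probability $1-o(1)$ we get $\max_{\mathcal D}(g-g_0)\ge-o(1)$.

Diagonalizing over rational discs gives events of probability $1-o(1)$ along which both bounds hold for every such disc. Take any sequence of forms from these events.

By [H, Theorem 4.1.9], every subsequence has a further subsequence on which $g$ converges in $L^1_{\rm loc}$ to a subharmonic function $g_\infty$, with
$$\limsup\max_{\mathcal D}(g-g_0)\le\max_{\mathcal D}(g_\infty-g_0).$$
The upper bound gives $g_\infty\le g_0$. The lower bound and upper semicontinuity give $g_\infty\ge g_0$.

Hence the Laplacian of $g$ converges weakly to that of $g_0$, which is Lebesgue measure. So $G$ has $(1+o(1))\kappa R^2/(2K)\sim kr^2/4$ zeros in any disc $|\zeta|\le(1+o(1))R$. The ball $B(z,r)$ lies between two such discs. ∎

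## 8. Proof of Theorem 4

Let $E_f$ be the sum of $1/p^a$ over the prime powers $p^a\le k$ with $|\lambda(p^a)|<1/\log k$.

**Lemma 10.** *$E_f\to0$ in $\mathbb P_k$-probability.*

*Proof.* Murty and Sinha [MS, Theorem 2] proved that for intervals $I\subset[-2,2]$,
$$\mathbb P_k(\lambda(p)\in I)=\mu_p(I)+O(\log p/\log k),$$
where the measures $\mu_p$ have uniformly bounded densities.

Since $\lambda(p^a)$ is a nonzero polynomial in $\lambda(p)$, each fixed $p^a$ occurs in $E_f$ with probability $o(1)$. By dominated convergence, the terms with $a\ge2$ have mean $o(1)$. For fixed $\alpha\in(0,1)$, the primes $p\le k^\alpha$ contribute a mean
$$\ll\sum_{p\le k^\alpha}\frac{\log p}{p\log k}\ll\alpha.$$
It remains to show that the primes $k^\alpha<p\le k$ contribute $o(1)$ in probability.

Fix $j\ge1$ and put $A_f=\sum_{k^\alpha<p\le k}\lambda(p^j)/p$. By Newton and Thorne [NT], $\pi_f=\mathrm{sym}^jf$ is a cuspidal automorphic representation of $GL_{j+1}$. It has level one and analytic conductor $k^{O_j(1)}$, and $\lambda_{\pi_f}(p)=\lambda(p^j)$.

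Distinct forms of level one are not twists of each other. Their eigenvalues at primes are therefore jointly Sato–Tate distributed [T, Theorem 1.2], and so the $\pi_f$ are distinct. The large sieve of Thorner and Zaman [TZ, Theorem 1.1 and the remarks following it] gives a constant $C_j$ such that
$$\sum_{f\in\mathcal H_k}\Big|\sum_{n\le Q}a_n\lambda_{\pi_f}(n)\Big|^2\ll_{j,\varepsilon}Q^{1+\varepsilon}\sum_{n\le Q}|a_n|^2\qquad(Q\ge k^{C_j}).$$

Fix an integer $m>C_j/\alpha$. By Deligne's bound, the terms of $A_f^m$ with a repeated prime contribute $O(k^{-\alpha})$. Thus
$$A_f^m=\sum_{k^{\alpha m}<n\le k^m}\frac{b_n\lambda_{\pi_f}(n)}n+O(k^{-\alpha}),\qquad0\le b_n\le m!.$$
Applying the large sieve on dyadic ranges gives $\mathbb E_kA_f^{2m}\ll k^{-1+\varepsilon}+k^{-2\alpha}$. So $A_f\to0$ in probability.

Finally, majorize $1_{[-\varepsilon,\varepsilon]}$ on $[-2,2]$ by a polynomial with Sato–Tate mean $O(\varepsilon)$. Its value at $\lambda(p)$ is a fixed linear combination of the $\lambda(p^j)$, with constant term $O(\varepsilon)$. Hence the primes $p>k^\alpha$ contribute at most $O(\varepsilon\log(1/\alpha))+o_P(1)$ to $E_f$. Let $\varepsilon\to0$, and then $\alpha\to0$. ∎

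Choose $\mathcal S_k$ of probability $1-o(1)$ on which $E_f=o(1)$ uniformly, and let $f\in\mathcal S_k$. Call $n$ *large* if $|\lambda(n)|\ge k^{-1/20}$.

By multiplicativity, $n\le k$ is large provided that it has at most $(\log\log k)^2$ distinct prime factors and is divisible by no prime power counted in $E_f$. So, uniformly for $1\le Q\le k$,
$$\#\{n\le Q:\ n\text{ is not large}\}\le Q\big(E_f+O(1/\log\log k)\big)=o(Q).\tag{8.1}$$

We finish with the one-term approximation of [GS]. Let $n\le\sqrt{k/\log k}$ and $m\ne n$. Then $\varphi(m/n)\ge|m-n|/(4n^2)$, so $w(m/n)\le k^{-|m-n|/9}$. With $y_n=\kappa/(2\pi n)$, it follows that
$$F(x+iy_n)=\lambda(n)e(nx)+O(k^{-1/10}).$$
If $n$ is large, Rouché's theorem shows that $f$, as a function of $q=e(z)$, has exactly $n$ zeros in $|q|<e^{-2\pi y_n}$ and none on the boundary circle. This count includes the simple zero at $q=0$.

If $n$ and $n+1$ are both large, the annulus between their circles contains exactly one zero. The zeros are symmetric under $q\mapsto\bar q$, so this zero has $q\in\mathbb R$. It therefore lies on $\delta_1\cup\delta_2$.

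Put $N_0=\kappa/(2\pi Y)$. Then $N_0\to\infty$ and $2N_0\le\sqrt{k/\log k}$. By (8.1), there are at least $(1-o(1))N_0$ real zeros with $y\ge Y$. Again by (8.1), there is a large integer in $(N_0,(1+o(1))N_0]$. So there are at most $(1+o(1))N_0$ zeros with $y\ge Y$ in total. Since $N_0\sim k/(4\pi Y)$, the theorem follows. ∎
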